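\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\I}{\mathcal I}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Pathwise uniqueness for the stochastic mKdV equation]{On pathwise uniqueness for the periodic stochastic modified Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the modified Korteweg-de Vries equation on the circle, driven by the additive noise $\jb{\partial_x}^{-\beta}\dot W$, has local solutions which are unique in law for every $\beta>1/2$, and pathwise unique if and only if $\beta\ge 3/4$. For $\beta<3/4$, almost every realization of the noise gives rise to uncountably many solutions. For a suitable noise this also happens in $C_tH^s_x$, for any $s<1/2$, and thus in spaces where the unforced equation is unconditionally well-posed. Integrability is not used.
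\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the Cauchy problem for the modified Korteweg-de Vries (mKdV) equation with an additive noise,
\begin{align}
&du+\big(\partial_x^3u+\mu\,\partial_x(u^3)\big)\,dt=\phi\,dW,\label{eq}\\
&u(0)=u_0.\label{ini}
\end{align}
Here $u$ is real, $x\in\T=\R/2\pi\Z$, $\mu=\pm1$, $W$ is a cylindrical Wiener process on $L^2(\T)$ and $\phi$ is a Fourier multiplier. The basic example is $\phi=\jb{\partial_x}^{-\beta}$, for which $\phi W$ takes values in $L^2(\T)$ exactly when $\beta>1/2$.

For $\phi=0$, Bourgain \cite{B} obtained local well-posedness in $H^s(\T)$ for $s\ge1/2$. His first step is to pass to a frame moving with speed $3\mu\, m(u)$, where $m(u)$ is the mean of $u^2$. This gives the \emph{renormalized} equation, in which $u^3$ is replaced by $u^3-3m(u)u$. Takaoka and Tsutsumi \cite{TT} reached $s>3/8$, and Nakanishi, Takaoka and Tsutsumi \cite{NTT} reached $s>1/3$. Unconditional uniqueness, that is, uniqueness without any auxiliary space, is due to Kwon and Oh \cite{KO} for $s\ge1/2$ and to Molinet, Pilod and Vento \cite{MPV} for $s\ge1/3$. The renormalized equation is also well-posed in Fourier-Lebesgue spaces, see \cite{KM,C}.

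Complete integrability leads further. The flow extends continuously to $L^2(\T)$, by Kappeler and Topalov \cite{KT} in the defocusing case and by Forlano \cite{F} for both signs, and this is optimal \cite{M}. On the line, Ouyang \cite{Ou} recently proved the uniqueness of defocusing Green solutions in $C_tL^2_x$. In the opposite direction, convex integration yields non-unique solutions, in an extended sense, outside $C_tL^3_x$ \cite{GMPR}.

One reason given in \cite{MPV} for avoiding integrability is to have a theory that survives perturbations of the equation. Random forcing is a standard test of this, and the KdV equation passes it. The periodic stochastic KdV equation is pathwise well-posed at low regularity \cite{BDT}, and unconditional uniqueness in $L^2$ was recently extended to the stochastic equation, on the line \cite{GOT} and on the circle \cite{GOSW}. It is natural to ask whether the theory of mKdV below $H^{1/2}(\T)$ passes the same test.

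We prove that uniqueness survives in law but not pathwise, and we locate the transition. For $\phi=\jb{\partial_x}^{-\beta}$, local solutions exist and are unique in law for all $\beta>1/2$. They are determined by the noise if and only if $\beta\ge3/4$. On the Sobolev scale the transition is at $s=1/2$. In particular, the uniqueness theorem of \cite{MPV} becomes false under forcing in its whole new range $1/3\le s<1/2$. The first stochastic differential equation with a unique law and no strong solution is due to Tsirelson \cite{Ts}, and a similar phenomenon occurs for rough stochastic flows \cite{LR}. We know of no earlier example among dispersive equations with additive noise.

Informally, the obstruction is Bourgain's change of frame. The renormalized equation is pathwise well-posed for all $\beta>1/2$, and a translated noise has the same law as the original one. This gives uniqueness in law. But the mass is no longer conserved, so the position of the frame depends on the solution. If the frames of two solutions are at distance $Y$, the noise feeds their masses at different rates, and $Y$ behaves like a solution of
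\begin{equation}\label{model}
d\dot Y=|Y|^h\,db,\qquad h=2\beta-\tfrac12,
\end{equation}
where $b$ is a Brownian motion. Gomez, Lee, Mueller, Neuman and Salins \cite{GLMNS} showed, by a time change to integrated Brownian motion, that \eqref{model} has non-trivial solutions issued from the origin when $0<h<1$. We borrow this time change. To reduce \eqref{eq} to \eqref{model} we need a trilinear estimate which accepts Brownian forcing and controls differences in negative norms. Its use of a Besov norm of order $1/2$ in time goes back to de Bouard, Debussche and Tsutsumi \cite{BDT}.

\section{Notations, function spaces and statement of the results}

We write $u=\sum_k\hat u(k)e^{ikx}$, $m(u)=\sum_k|\hat u(k)|^2$ and $\jb k=1+|k|$. The noise is $W=\sum_kB_ke^{ikx}$. Here $B_0$ is a real Brownian motion, the $B_k$, $k\ge1$, are complex ones with $\mathbb E|B_k(t)|^2=t$, all of these are independent, and $B_{-k}=\overline{B_k}$. The symbol of $\phi$ satisfies $\phi_k=\phi_{-k}\ge0$.

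\begin{definition}
A \emph{solution} is a triple $(u,\tau,W)$ on a filtered probability space, where $W$ is a Wiener process for the filtration, $\tau$ is a stopping time with $0<\tau\le1$, and $u$ is adapted, belongs a.s. to $C([0,\tau];L^2(\T))\cap L^3(]0,\tau[\times\T)$ and satisfies \eqref{eq}-\eqref{ini} in the sense of distributions. It is \emph{strong} if this remains true for the completed filtration of $W$.
\end{definition}

The \emph{profile} of a solution is the sequence $a=(a_k)_{k\in\Z}$ given by
\begin{equation}\label{profile}
a_k(t)=e^{-ik^3t+ikX(t)}\hat u(t,k),\qquad X(t)=3\mu\int_0^{t\wedge\tau}m(u(s))\,ds .
\end{equation}
For $p>2$ and an interval $J$, we define on continuous functions
\[
[f]_J=\sup_{\delta>0}\delta^{-\frac12}\|f(\cdot+\delta)-f\|_{L^p(J\cap(J-\delta))},\qquad
\|f\|_{V(J)}=\|f\|_{L^\infty(J)}+[f]_J,
\]
and we set $\|a\|_{\X^\sigma(J)}=\sup_k\jb k^\sigma\|a_k\|_{V(J)}$.

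\begin{definition}
A solution is \emph{admissible} if, for some $\sigma>1/2$ and $p>2$, its profile belongs a.s. to $\X^\sigma([0,\tau])$.
\end{definition}

\begin{theorem}\label{main}
Let $\beta>1/2$, $\phi_k\sim\jb k^{-\beta}$ and $|\hat u_0(k)|\lesssim\jb k^{-\min(\beta,3/4)}$.
\begin{enumerate}
\item[(i)] There exists an admissible solution. It is unique in law, up to the choice of $\tau$: there is a measurable map $\mathcal U$ such that every admissible solution coincides on $[0,\tau]$ with $\mathcal U(\widetilde W)$, for some cylindrical Wiener process $\widetilde W$.
\item[(ii)] If $\beta\ge3/4$, two admissible solutions on the same filtered space with the same $W$ coincide on $[0,\tau\wedge\tau']$, and there is a strong admissible solution.
\item[(iii)] If $\beta<3/4$, let $(u,\tau)$ and $(u',\tau')$ be two copies of an admissible solution which are independent conditionally on $W$. Then, almost surely, $u\not\equiv u'$ on $[0,t]$ for every $0<t\le\tau\wedge\tau'$. In particular no admissible solution is strong, and for almost every $W$ there are uncountably many solutions.
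\item[(iv)] If $\beta>2/3$, every solution such that $\sup_{t\le\tau}\sup_k\jb k^{s}|\hat u(t,k)|<\infty$ a.s., for some $s>2/3$, is admissible.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{sob}
Assume that $\sum_k\jb k^{2s}\phi_k^2<\infty$, so that $\phi W\in C_tH^s_x$.
\begin{enumerate}
\item[(i)] If $s>1/2$ and $u_0\in H^s(\T)$, the conclusions {\rm(i)} and {\rm(ii)} of Theorem \ref{main} hold.
\item[(ii)] For every $0\le s<1/2$ there is such a $\phi$ for which, with $u_0=0$, there is an admissible solution in $C([0,\tau];H^s(\T))$ and the conclusion {\rm(iii)} of Theorem \ref{main} holds.
\end{enumerate}
\end{theorem}

\begin{remark}
The condition $s>2/3$ in (iv) is the one under which $|\hat u(k)|\lesssim\jb k^{-s}$ forces $u\in L^3(\T)$. Thus for $\beta>2/3$, hence on both sides of the transition, Theorem \ref{main} needs no auxiliary space. For $\beta\le2/3$, uniqueness in law and the absence of strong solutions are proved only in the admissible class. All our results are local in time, and we do not treat $s=1/2$ in Theorem \ref{sob}.
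\end{remark}

\subsection{Function spaces}
The space $V(J)$ is an algebra. With $\vartheta=\frac12-\frac1p$, the Besov embedding on an interval (see \cite{S}) reads
\begin{equation}\label{holder}
|f(t)-f(t')|\lesssim|t-t'|^{\vartheta}[f]_J,\qquad t,t'\in J .
\end{equation}
By scaling, the constant does not depend on $J$. Integrating the $p$-th power of \eqref{holder} near the endpoints shows that the extension of $f$ by constants outside $J$ satisfies $[f]_\R\lesssim[f]_J$. Consequently, the norm on a union of adjacent intervals is controlled by the sum of the norms on the pieces.

In Sections \ref{s3} to \ref{s5} we assume
\begin{equation}\label{H}
\tfrac12<\beta\le\tfrac34,\qquad|\hat u_0(k)|+\phi_k\lesssim\jb k^{-\beta},
\end{equation}
and we fix $\frac12<\sigma<\beta$ and $2<p<q:=\frac1{1-\sigma}$. The spaces grow when $\sigma$ or $p$ decreases, so one such pair serves for any two admissible solutions. We write $\ell(k)=(1+\log\jb k)^{1/2}$.

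\subsection{The renormalized equation}
Let $\Gamma(k)$ be the set of $(k_1,k_2,k_3)\in\Z^3$ with $k_1+k_2+k_3=k$ and $k_i\ne k$ for all $i$. On this set,
\[
\Omega:=k_1^3+k_2^3+k_3^3-k^3=-3(k-k_1)(k-k_2)(k-k_3)\ne0 .
\]
If $u$ is a real trigonometric polynomial and $k\ne0$, then
\begin{equation}\label{cube}
\widehat{u^3}(k)=3m(u)\hat u(k)-3|\hat u(k)|^2\hat u(k)+\sum_{\Gamma(k)}\hat u(k_1)\hat u(k_2)\hat u(k_3).
\end{equation}
Given a solution, we put
\begin{equation}\label{Z}
\widetilde B_k(t)=\int_0^te^{-ik^3s+ikX(s)}\,dB_k(s),\qquad Z_k=\hat u_0(k)+\phi_k\widetilde B_k .
\end{equation}
By L\'evy's theorem, $\widetilde W=\sum_k\widetilde B_ke^{ikx}$ is again a cylindrical Wiener process. By \eqref{cube} and It\^o's product rule, \eqref{eq}-\eqref{ini} takes the form
\begin{equation}\label{ren}
a=Z+\I(a,a,a),
\end{equation}
where
\[
\I_k(a^1,a^2,a^3)(t)=i\mu k\int_0^t\Big(3a^1_ka^2_ka^3_{-k}-\sum_{\Gamma(k)}e^{is\Omega}a^1_{k_1}a^2_{k_2}a^3_{k_3}\Big)ds .
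\]
For admissible solutions this is justified in Remark \ref{just} below.

\section{A priori estimates on solutions}\label{s3}

\subsection{Preliminaries}

\begin{lemma}\label{expsum}
Let $\Omega_1,\dots,\Omega_n$ be integers, no value being taken more than twice, and let $\|f_j\|_{V(\R)}\le1$. On every interval $I$ of length one,
\[
\Big\|\sum_je^{it\Omega_j}f_j\Big\|_{L^q(I)}\lesssim n^{1-\frac1q}\log(2n).
\]
\end{lemma}

\begin{proof}
Multiply the $f_j$ by a cutoff equal to one on $I$. Their Littlewood-Paley pieces then satisfy $\|f_{j,N}\|_{L^2}\lesssim N^{-1/2}$. The spectra of the functions $e^{it\Omega_j}f_{j,N}$ overlap at most $O(\min(N,n))$ times, so their sum over $j$ is $O(\min(n^{1/2},nN^{-1/2}))$ in $L^2$. Summing over dyadic $N\ge1$ gives the bound $n^{1/2}\log(2n)$ in $L^2(I)$. We interpolate with the trivial bound $n$ in $L^\infty$.
\end{proof}

For $k\neq0$, we split $\Gamma(k)$ into \emph{blocks} $\B$ on which $K_i\le\jb{k_i}<2K_i$ and $M_i\le|k-k_i|<2M_i$, with $K_i,M_i$ dyadic. On a block, $3L\le|\Omega|\le24L$, where $L=M_1M_2M_3$. Let $P_i=\min(K_i,M_i)$, and let $n_-$ and $n_+$ be the smallest and the middle one of $P_1,P_2,P_3$.

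The frequency $k_i$ lies in $O(1)$ intervals of length $P_i$. Since $k_1+k_2+k_3$ is fixed, each $k_i$ takes $O(n_+)$ values on $\B$, and one of them takes $O(n_-)$ values. Hence, for each $j\in\{1,2,3\}$ and $0<\nu\le1$,
\begin{equation}\label{fibre}
\sum_{l\in\Z}\big(\#\{(k_1,k_2,k_3)\in\B:k_j=l\}\big)^\nu\lesssim n_+n_-^\nu .
\end{equation}

\begin{lemma}\label{count}
Let $\frac12<\nu\le1$. Assume that $s_1,s_2,s_3<\nu$, that $s_i+s_j>0$ for $i\ne j$, and that $s_1+s_2+s_3>\nu-\frac12$. Then
\[
\sum_\B|k|L^{-\frac12}n_+n_-^\nu\prod_{i=1}^3K_i^{-s_i}\lesssim\sum_{\{i,j,l\}=\{1,2,3\}}|k|^{-s_i}\sum_{\substack{1\le P\le|k|\\ P\text{ dyadic}}}P^{\frac12+\nu-s_j-s_l}.
\]
\end{lemma}

\begin{proof}
Put $K=|k|$, $\bar s=s_1+s_2+s_3$ and $w_i=M_i^{-1/2}K_i^{-s_i}$. If $P_i\gtrsim K$, then $w_i\sim P_i^{-1/2-s_i}$. If $P_i\ll K$, the index $i$ is either \emph{near}, meaning $k_i=k+O(P_i)$ and $w_i\sim P_i^{-1/2}K^{-s_i}$, or \emph{low}, meaning $k_i=O(P_i)$ and $w_i\sim K^{-1/2}P_i^{-s_i}$. There are $O(1)$ blocks with given $P_1,P_2,P_3$. By symmetry we assume $P_1\ge P_2\ge P_3$, so the general term is $Kw_1w_2w_3P_2P_3^\nu$. Note that the right-hand side dominates $K^{1/2+\nu-\bar s}$.

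\smallskip\noindent\textbf{Case 1: $P_2\gtrsim K$.} Then $P_1\sim P_2$ and the term is $KP_2^{-s_1-s_2}w_3P_3^\nu$. The sum of $w_3P_3^\nu$ over $P_3\ll K$ is $O(K^{\nu-1/2-s_3})$, which contributes $K^{1/2+\nu-\bar s}$. The range $P_3\gtrsim K$ contributes $K\sum_{P_3\gtrsim K}P_3^{\nu-1/2-\bar s}$, which has the same size.

\smallskip\noindent\textbf{Case 2: $P_2\ll K$, and the indices $2,3$ are near.} Then $k_1=-k+O(P_2)$ and $P_1\sim K$. The term is $K^{1/2-\bar s}P_2^{1/2}P_3^{\nu-1/2}$, and its sum is $O(K^{1/2+\nu-\bar s})$.

\smallskip\noindent\textbf{Case 3: $P_2\ll K$, and one of the indices $2,3$ is low.} From $k_1=k-k_2-k_3$ we see that $P_1\sim P_2$, and that one index $i$ is near while the two others $j,l$ are low. The term is $K^{-s_i}P_i^{-1/2}P_j^{-s_j}P_l^{-s_l}P_2P_3^\nu$. The power of $P_3$ is positive, so the sum over $P_3\le P_2$ is $O(K^{-s_i}P_2^{1/2+\nu-s_j-s_l})$.
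\end{proof}

\subsection{The trilinear estimate}

\begin{proposition}\label{tri}
There is $\theta>0$ with the following property. Let $J$ be an interval of length $T\le1$, and let the integral in $\I$ start at its left endpoint. If $-\frac12\le\sigma'\le\sigma$ and $(s_1,s_2,s_3)$ is a permutation of $(\sigma',\sigma,\sigma)$, then
\[
\|\I(a^1,a^2,a^3)\|_{\X^{\sigma'}(J)}\lesssim T^\theta\prod_{i=1}^3\|a^i\|_{\X^{s_i}(J)} .
\]
The sum over the blocks which defines $\I_k$ converges absolutely in $V(J)$.
\end{proposition}

\begin{proof}
We normalize the three norms to one and extend the functions by constants. By \eqref{holder} it suffices to bound $[\I_k]_J$. The term $ka^1_ka^2_ka^3_{-k}$ is $O(\jb k^{-\sigma'})$, because $2\sigma>1$, so it contributes $T^{1/2}\jb k^{-\sigma'}$.

Fix $\nu$ with $\sigma<\nu<2\sigma-\frac12$, a frequency $k\ne0$ and a block $\B$. Let $\varphi$ be a Schwartz function with integral one and spectrum in $[-\frac12,\frac12]$. We write $f=f^\flat+f^\sharp$, with $f^\flat=L\varphi(L\,\cdot)*f$. Then
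\[
\|f^\flat\|_{V(\R)}\lesssim\|f\|_{V(\R)},\qquad\|f^\sharp\|_{L^p(\R)}\lesssim L^{-\frac12}[f]_\R .
\]
We decompose
\begin{equation}\label{split}
\sum_\B e^{it\Omega}a^1_{k_1}a^2_{k_2}a^3_{k_3}=g_0+g_1+g_2+g_3,
\end{equation}
the sum being over the triples of this block. In $g_0$ all three factors carry $\flat$. In $g_j$, $j\geq1$, the $j$-th factor carries $\sharp$, the earlier ones carry $\flat$, and the later ones are unchanged.

When one frequency $k_j$ is fixed, $\Omega$ is a polynomial of degree two in the remaining free frequency. We can therefore apply Lemma \ref{expsum} to the products of the two other factors, and then sum over $k_j$ by \eqref{fibre}. Since $1-\frac1q=\sigma<\nu$ and $p<q$, H\"older's inequality gives, with $N_\B=n_+n_-^\nu\prod_iK_i^{-s_i}$,
\[
\sup_{|I|=1}\|g_0\|_{L^q(I)}\lesssim N_\B,\qquad\|g_j\|_{L^{p/2}(J)}\lesssim L^{-\frac12}N_\B\quad(j=1,2,3).
\]

The spectrum of $g_0$ lies in the region where the time frequency has size $\sim L$. Thus $g_0$ has a primitive $\Phi=\psi(L\,\cdot)*g_0$, with a fixed Schwartz function $\psi$, and $\|\Phi\|_{L^q(J)}\lesssim L^{-1}N_\B$. It follows that
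\begin{equation}\label{g0}
[\Phi]_J\lesssim\|\Phi\|_{L^p(J)}^{\frac12}\|g_0\|_{L^p(J)}^{\frac12}\lesssim T^{\frac1p-\frac1q}L^{-\frac12}N_\B .
\end{equation}
For $j\ge1$, Young's inequality gives
\[
\Big[\int^tg_j\Big]_J\le\sup_{\delta\le T}\delta^{\frac12-\frac1p}\|g_j\|_{L^{p/2}(J)}\lesssim T^{\vartheta}L^{-\frac12}N_\B .
\]

It remains to sum $|k|L^{-1/2}N_\B$ over the blocks. Lemma \ref{count} applies. In each term of its right-hand side, $s_j+s_l=2\sigma+\sigma'-s_i$ with $s_i\ge\sigma'$. This term is therefore at most $|k|^{-\sigma'}\sum_PP^{1/2+\nu-2\sigma}\lesssim|k|^{-\sigma'}$.
\end{proof}

\begin{remark}\label{just}
Let $\Pi_N$ be the projection on $\jb k<N$, with $N$ dyadic. If $a\in\X^\sigma(J)$, then $\sum_k\|a_k\|^2_{H^{1/3}(J)}<\infty$. By Bourgain's embedding $X^{0,1/3}\subset L^4$ \cite{B} and the translation invariance of $L^4(\T)$, the function $u$ defined by \eqref{profile} belongs to $C_tL^2_x\cap L^4_{t,x}$, and $\Pi_Nu\to u$ in this space. We apply \eqref{cube} to $\Pi_Nu$ and let $N\to\infty$. This shows that \eqref{eq}-\eqref{ini} and \eqref{ren} are equivalent for profiles in $\X^\sigma$, and that $\I_k(a,a,a)$ is absolutely continuous.
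\end{remark}

\subsection{Uniform estimates on solutions}

\begin{proposition}\label{lwp}
Let $Z,Z'\in\X^\sigma([0,1])$.
\begin{enumerate}
\item[(a)] If $\|Z\|_{\X^\sigma([0,T])}\le\Lambda$ and $T\le T(\Lambda)$, then \eqref{ren} has a solution in $\X^\sigma([0,T])$ of norm at most $2\Lambda$. It can be continued as long as $\sup_k\jb k^\sigma|a_k(t)|$ remains bounded. It is a measurable and non-anticipating function of $Z$.
\item[(b)] Let $a,a'\in\X^\sigma([0,T])$, $T\le1$, be solutions associated with $Z,Z'$. Then, for $-\frac12\le\sigma'\le\sigma$,
\[
\|a-a'\|_{\X^{\sigma'}([0,T])}\le C\|Z-Z'\|_{\X^{\sigma'}([0,T])},
\]
where $C$ depends on $a,a'$ only through their norms in $\X^\sigma([0,T])$.
\item[(c)] If $\|Z_k\|_{V([0,1])}\le\Lambda\jb k^{-\beta}\ell(k)$ for all $k$, then $\|a_k\|_{V([0,T])}\le C\Lambda\jb k^{-\beta}\ell(k)$, with $C$ as in {\rm(b)}.
\end{enumerate}
\end{proposition}

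\begin{proof}
Part (a) follows from Proposition \ref{tri} by contraction, restarted from $a(t)$ when needed. For (b), we split $[0,T]$ into intervals so short that the difference of the cubic terms can be absorbed, and we iterate.

For (c), note that \eqref{ren} is invariant under $(a_j,Z_j)\mapsto(e^{ijz}a_j,e^{ijz}Z_j)$. By (b) with $\sigma'=\beta-1$, for $0<z\le\frac12$,
\[
\jb k^{\beta-1}|e^{ikz}-1|\,\|a_k\|_V\lesssim C\Lambda\sup_j\jb j^{-1}\min(1,|j|z)\ell(j)\lesssim C\Lambda z\big(\log\tfrac1z\big)^{\frac12}.
\]
We take $z=1/(2|k|)$ if $k\ne0$, and we note that $a_0=Z_0$.
\end{proof}

\begin{lemma}\label{brown}
There are $C,c>0$ such that, for $k\ge1$ and any predictable complex process $H$ with $|H|\le1$,
\[
\PP\Big(\Big\|\int_0^\cdot H\,dB_k\Big\|_{V([0,1])}>\lambda\Big)\le Ce^{-c\lambda^2}.
\]
\end{lemma}

\begin{proof}
Brownian paths belong a.s. to $B^{1/2}_{p,\infty}(0,1)$ \cite{Ro}. For $H=1$ the claim thus follows from Fernique's theorem. In general we write $H=\frac12(U_++U_-)$, with $U_\pm$ predictable and of modulus one. The two integrals $\int U_\pm\,dB_k$ are Brownian motions.
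\end{proof}

By a union bound, the process $Z$ in \eqref{Z} satisfies a.s. the hypothesis of Proposition \ref{lwp}(c). In particular $Z\in\X^\sigma([0,1])$.

\begin{lemma}\label{mass}
The profile of an admissible solution satisfies, for $t\le\tau$,
\[
m(u(t))=m(u_0)+t\sum_k\phi_k^2+2\sum_k\phi_k\int_0^t\overline{a_k}\,d\widetilde B_k .
\]
\end{lemma}

\begin{proof}
Let $a^N$ solve the finite-dimensional equation $a^N=\Pi_NZ+\Pi_N\I(a^N,a^N,a^N)$. Its drift conserves $\sum_k|a_k^N|^2$, so it is global, and It\^o's formula gives the truncated identity. The profile $a$ solves the same equation with $\Pi_NZ$ replaced by $\Pi_NZ+(1-\Pi_N)a$. By Proposition \ref{lwp}(c), $(1-\Pi_N)a\to0$ in $\X^\sigma([0,\tau])$. Parts (a) and (b) hold uniformly for $\Pi_N\I$, so $a^N\to a$ a.s. in $\X^\sigma([0,\tau])\subset C([0,\tau];\ell^2)$. We can then pass to the limit.
\end{proof}

We end this section by removing the auxiliary space.

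\begin{proposition}\label{uncond}
Let $\frac23<s<\beta$. A solution with $\sup_{t\le\tau}\sup_k\jb k^s|\hat u(t,k)|<\infty$ a.s. is admissible.
\end{proposition}

\begin{proof}
We argue pathwise on $J=[0,\tau]$, and write $\Delta_\delta f=f(\cdot+\delta)-f$. Since $\hat u(t)$ is bounded in $\ell^{3/2}$, the sum in \eqref{cube} converges absolutely and is bounded. Hence \eqref{ren} holds, with $|\partial_t\I_k|\lesssim\jb k$, and
\[
\|\Delta_\delta a_k\|_{L^p}\lesssim\min\big(\jb k^{-s},\ \delta^{\frac12}\jb k^{-s}+\delta\jb k\big)\lesssim\delta^{\frac12}\jb k^{\frac{1-s}2}.
\]
Thus $a\in\X^{-1/6}(J)$.

Put $s_*=3s-\frac32\in\,]\frac12,s[$, and assume that $a\in\X^{r}(J)$ with $-\frac16\le r\le s_*$. We use \eqref{split} again, but now we bound the sums over $\B$ by the triangle inequality. The factor carrying $\sharp$ is estimated in $\X^r$, and all other factors in $L^\infty_t$. By \eqref{g0} and Lemma \ref{count} with $\nu=1$, the terms $g_0$ contribute $O(\jb k^{3/2-3s})=O(\jb k^{-s_*})$ to $[a_k]_J$. The same bound holds for $Z_k$ and for the term $k|a_k|^2a_k$. The terms $g_1,g_2,g_3$ contribute a function whose derivative is $O(\jb k^{3/2-2s-r})$ in $L^p(J)$. Therefore
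\[
\|\Delta_\delta a_k\|_{L^p}\lesssim\min\big(\jb k^{-s},\ \delta^{\frac12}\jb k^{-s_*}+\delta\jb k^{s-s_*-r}\big)\lesssim\delta^{\frac12}\jb k^{-\frac{r+s_*}2}.
\]
So $r$ may be replaced by $(r+s_*)/2$. After finitely many steps, $r>\frac12$.
\end{proof}

\section{Estimates for the difference}\label{s4}

For $t_0\in[0,1[$ and $y\ge0$, let $W^y$ be the Wiener process whose modes satisfy
\[
dB_k^y=dB_k\quad\text{for }t\le t_0,\qquad dB_k^y=e^{-iky}dB_k\quad\text{for }t>t_0 .
\]
Consider two admissible solutions $(u,\tau,W)$ and $(u',\tau',W^y)$ on the same filtered space, with the same datum. Primes refer to the second one. We put
\[
\bar\tau=\tau\wedge\tau',\qquad Y=X-X'+y\mathbf 1_{t\ge t_0},\qquad\dot Y=3\mu\big(m(u)-m(u')\big).
\]
On $[0,\bar\tau]$ we have $d\widetilde B'_k=e^{-ikY}d\widetilde B_k$. By Lemma \ref{mass}, $\dot Y$ is a continuous local martingale, with quadratic variation
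\begin{equation}\label{QV}
A(t)=\int_0^tR(s)^2ds,\qquad R^2=36\sum_k\phi_k^2\,|a_k-e^{ikY}a_k'|^2 .
\end{equation}
For $t\ge t_0$, the last modulus equals $|\hat u(t,k)-e^{iky}\hat u'(t,k)|$. For $n\ge1$, let
\[
T_n=\bar\tau\wedge\inf\{t:|Y(t)|\ge2^{-n}\}.
\]

\begin{lemma}\label{diff}
There is an a.s. finite random variable $C_\omega$ such that, for all $k$ and $n$,
\[
\|a_k-a_k'\|_{V([0,T_n])}+\min(1,\jb k2^{-n})\|a_k'\|_{V([0,\bar\tau])}\le C_\omega\jb k^{-\beta}\min(1,\jb k2^{-n})\sqrt{n+\log\jb k}.
\]
The tails of $C_\omega$ are controlled by the laws of $\|a\|_{\X^\sigma([0,\tau])}$ and $\|a'\|_{\X^\sigma([0,\tau'])}$, uniformly in $y$.
\end{lemma}

\begin{proof}
We have $Z_k-Z_k'=\phi_k\int(1-e^{-ikY})\,d\widetilde B_k$, and the integrand is at most $\min(2,|k|2^{-n})$ in modulus before $T_n$. By Lemma \ref{brown} and a union bound over $k$ and $n$,
\[
\|Z_k-Z_k'\|_{V([0,T_n])}\le\Lambda\,\jb k^{-\beta}\min(1,\jb k2^{-n})\sqrt{n+\log\jb k},
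\]
where the tails of $\Lambda$ do not depend on the solutions. Hence $\|Z-Z'\|_{\X^{\beta-1}([0,T_n])}\lesssim\Lambda2^{-n}\sqrt n$. Proposition \ref{lwp}(b) gives the bound on $a_k-a'_k$ when $\jb k\le2^n$. The remaining bounds follow from Proposition \ref{lwp}(c).
\end{proof}

\begin{proposition}\label{unique}
Assume that
\begin{equation}\label{osgood}
\sum_{|k|\le K}\jb k^{2-2\beta}\phi_k^2\lesssim\log K,\qquad K\ge2 .
\end{equation}
If $y=0$, then $u=u'$ a.s. on $[0,\bar\tau]$.
\end{proposition}

\begin{proof}
We insert Lemma \ref{diff} in \eqref{QV}. By \eqref{osgood}, on $[0,T_n]$,
\[
R^2\lesssim C_\omega^2\Big(n^24^{-n}+\sum_{j>n}j^24^{-j}\Big)\lesssim C_\omega^2n^24^{-n}.
\]
The Dambis-Dubins-Schwarz theorem gives $\dot Y=b(A)$ for a Brownian motion $b$. By the law of the iterated logarithm, a.s. for large $n$,
\[
\sup_{[0,T_n]}|\dot Y|\lesssim C_\omega\,n2^{-n}\sqrt{\log n}.
\]
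Suppose that $Y\not\equiv0$ on $[0,\bar\tau]$. For large $n$, $|Y|$ then goes from $2^{-n-1}$ to $2^{-n}$ between $T_{n+1}$ and $T_n$. Hence $T_n-T_{n+1}\gtrsim(C_\omega n\sqrt{\log n})^{-1}$. The sum of these lower bounds diverges, which is absurd. So $Y\equiv0$. It follows that $Z=Z'$, then $a=a'$, and finally $u=u'$.
\end{proof}

\section{The separation estimate}\label{s5}

In this section we assume, in addition to \eqref{H}, that
\begin{equation}\label{rough}
\phi_k\sim\jb k^{-\beta}\mathbf 1_E(k),\qquad\#\big(E\cap[K,2K[\big)\sim K^d\ \text{ for large }K,\qquad4\beta<2+d,
\end{equation}
where $E=-E\subset\Z$ and $0<d\le1$. We set
\[
h=2\beta-\frac d2\in\,\Big]\frac12,1\Big[,\qquad\gamma=\frac3{2h+1}>1,\qquad c=\frac{\vartheta(\gamma-1)}2,\qquad\kappa=\frac c{20},
\]
and we fix $\eps>0$ much smaller than $\kappa$. For small $\xi>0$,
\begin{equation}\label{sumE}
\sum_{k\in E}\jb k^{-4\beta}\min(1,\jb k\xi)^2\log(\jb k/\xi)\lesssim\xi^{2h}\log(1/\xi).
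\end{equation}

The aim is to show that an arbitrarily small translation of the noise has an effect of fixed size.

\begin{proposition}\label{sep}
Let $(u,\tau,W)$ be an admissible solution and let $\eta>0$. For every small enough $t_0>0$ there is $c_0>0$ with the following property. Let $y>0$ be small enough, and let $(u',\tau',W^y)$ be a solution on the same filtered space, which has the same law as $(u,\tau,W)$ and coincides with it up to time $t_0$. Then
\[
\PP\Big(\bar\tau\ge2t_0,\ \sup_{t\le2t_0}\|u(t)-u'(t)\|_{L^2}\ge c_0\Big)\ge1-7\eta .
\]
\end{proposition}

\subsection{Non-degeneracy at time $t_0$}
We introduce the even function $F$ and its odd primitive $G$,
\[
F(z)=36\sum_k\phi_k^2|1-e^{ikz}|^2|a_k(t_0)|^2,\qquad G(z)=\int_0^zF .
\]

\begin{lemma}\label{nondeg}
If $t_0$ is small enough, there is $z_*>0$ such that, outside an event of probability $3\eta$, we have $\tau\ge2t_0$ and
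\begin{equation}\label{F}
|z|^{2h+\eps}\le F(z)\le|z|^{2h-\eps}\qquad\text{for }|z|\le z_* .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\Lambda$ such that $\|Z\|_{\X^\sigma([0,1])}\le\Lambda$ with probability at least $1-\eta$. Then choose $t_0\le T(\Lambda)$ such that $t_0^\theta\Lambda^2\ll1$ and $\PP(\tau<2t_0)\le\eta$. Let $\mathcal E$ be the event $\|Z\|_{\X^\sigma([0,t_0])}\le\Lambda$. On $\mathcal E$ we regard $a$ as the function of $Z$ given by Proposition \ref{lwp}(a). It suffices to show that, a.s. on $\mathcal E$, the bounds \eqref{F} hold for all small $z$. The upper bound follows from Proposition \ref{lwp}(c) and \eqref{sumE}.

For the lower bound, fix $k\in E$, $k\ge1$. On $[0,t_0]$, $\widetilde B_k$ is the sum of a Brownian bridge and of $(t/t_0)g$, where $g=\widetilde B_k(t_0)$ is independent of the bridge. We freeze the bridge and the other modes. Let $g,g^*$ be two values for which $\mathcal E$ holds, with corresponding $Z,Z^*$ and $a,a^*$. Then
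\[
\|a-a^*\|_{\X^\sigma([0,t_0])}\lesssim\|Z-Z^*\|_{\X^\sigma([0,t_0])}\lesssim t_0^{-\vartheta}\jb k^\sigma\phi_k|g-g^*| .
\]
By Proposition \ref{tri} and \eqref{holder}, the cubic terms in the mode $k$ differ at time $t_0$ by $O(t_0^\theta\Lambda^2\phi_k|g-g^*|)$. Therefore
\[
|a_k(t_0)-a_k^*(t_0)|\ge\tfrac12\phi_k|g-g^*| .
\]

Call $k$ \emph{bad} if $\mathcal E$ holds and $|a_k(t_0)|\le k^{-\eps/4}\phi_k$. The values of $g$ for which $k$ is bad form a set of diameter at most $4k^{-\eps/4}$. So $k$ is bad with probability $O(k^{-\eps/2}/t_0)$. By Markov's inequality and the Borel-Cantelli lemma, a.s. for all large dyadic $K$, at most half of the elements of $E\cap[K,2K[$ are bad. Given a small $z\neq0$, take $K$ with $1\le K|z|<2$. Then $|1-e^{ikz}|\gtrsim1$ for $K\le k<2K$, and on $\mathcal E$ we get $F(z)\gtrsim K^{d-4\beta-\eps/2}\sim|z|^{2h+\eps/2}$.
\end{proof}

\subsection{Integrated Brownian motion}
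The next lemma is a quantitative form of the fact that $(b,\int b)$ avoids the origin.

\begin{lemma}\label{kolm}
Let $b$ be a real Brownian motion and $v>0$. Put $w(s)=v+\int_0^sb$ and $\varrho_s=(v^{2/3}+s)^{1/2}$. If $\varrho_*$ is small enough, independently of $v$, the following holds with probability at least $1-\eta$. Whenever $0\le s'\le s$ and $\varrho_s\le\varrho_*$,
\begin{equation}\label{K}
|b(s)-b(s')|\le|s-s'|^{\frac12-\eps},\qquad|b(s)|+|w(s)|^{\frac13}\ge\varrho_s^{1+\eps}.
\end{equation}
\end{lemma}

\begin{proof}
With probability close to one, the first bound holds on $[0,\varrho_*^2]$, even with $\eps/100$ in place of $\eps$. We work on this event. Let $r\le2\varrho_*$ be a power of two, and let $r/2<\varrho_s\le r$.

If $s\le r^{2+\eps/4}$, then $v\sim r^3$ and $|w(s)-v|\le s^{3/2-\eps/100}\ll r^3$, so the second bound holds at $s$. Otherwise, suppose that it fails at $s$. Take a grid of step $r^{2+9\eps/4}$ in $[r^{2+\eps/4},r^2]$. At the last grid point $s_j\le s$ we have $|b(s_j)|\le2r^{1+\eps}$ and $|w(s_j)|\le3r^{3+3\eps}$. The Gaussian vector $(b(s_j),w(s_j))$ has a density bounded by $Cs_j^{-2}$. The probability that these two inequalities hold at some grid point is thus
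\[
O\big(r^{-9\eps/4}\,r^{4+4\eps}\,r^{-4-\eps/2}\big)=O(r^{5\eps/4}).
\]
We conclude by summing over $r$.
\end{proof}

\subsection{Proof of Proposition \ref{sep}}
We take $t_0$ as in Lemma \ref{nondeg}. We have $Y=0$ and $A=0$ before $t_0$, while $Y(t_0)=y$ and $\dot Y(t_0)=0$. Let $\Xi(t)=\sup_{[t_0,t]}|Y|$.

\smallskip\noindent\textbf{Step 1: freezing the profile.} Since $a(t_0)=a'(t_0)$,
\[
a_k(t)-e^{ikY}a_k'(t)=(1-e^{ikY})a_k(t_0)+(a_k-a_k')(t)+(1-e^{ikY})\big(a_k'(t)-a_k'(t_0)\big).
\]
We bound the last two terms by \eqref{holder} and Lemma \ref{diff}, with $2^{-n-1}\le\Xi(t)<2^{-n}$, and we sum by \eqref{sumE}. The tails of $C_\omega$ are uniform in $y$. After reducing $z_*$ we obtain, outside an event of probability $\eta$,
\begin{equation}\label{freeze}
\big|R(t)-F(Y(t))^{\frac12}\big|\le(t-t_0)^\vartheta\,\Xi(t)^{h-\eps}\qquad\text{if }t_0\le t\le\bar\tau,\ \Xi(t)\le z_* .
\end{equation}

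\smallskip\noindent\textbf{Step 2: time change.} On an enlarged space, $\dot Y=b(A)$, where $b$ is a Brownian motion independent of the past up to $t_0$. We apply Lemma \ref{kolm} with $v=G(y)$, conditionally on this past. We choose $\varrho_*$ small, independently of $y$, and in particular such that $\varrho_*^{\gamma-\kappa}\le z_*$ and $\varrho_*^{\gamma-1-\kappa}<t_0$. With probability at least $1-6\eta$, we have $\bar\tau\ge2t_0$ and \eqref{F}, \eqref{freeze}, \eqref{K} hold. From now on we argue on this event, with $y$ so small that $v^{2/3}\le\varrho_*^2/2$.

Put $\varrho(t)=\varrho_{A(t)}$, a continuous non-decreasing function. Since $dA=R^2dt$,
\begin{equation}\label{Gw}
w(A(t))-G(Y(t))=\int_{t_0}^t\big(R^2-F(Y)\big)\dot Y\,ds .
\end{equation}
Let $t_1\le2t_0$ be the largest time such that, on $[t_0,t_1]$, we have $\varrho\le\varrho_*$ and
\begin{equation}\label{boot}
t-t_0\le\varrho(t)^{\gamma-1-\kappa},\qquad\Xi(t)\le\varrho(t)^{\gamma-\kappa}.
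\end{equation}
These inequalities are strict at $t_0$, by \eqref{F} and $\varrho(t_0)^3=G(y)$. We will improve both of them on $[t_0,t_1]$. Below, $O(\eps)$ is bounded by an absolute multiple of $\eps$, and constants are absorbed by powers of $\varrho\le\varrho_*$.

\smallskip\noindent\textbf{Step 3: the bound on $\Xi$.} From \eqref{F}, \eqref{freeze}, \eqref{K} and \eqref{boot} we get
\begin{equation}\label{three}
|R-F(Y)^{\frac12}|\le\varrho^{h\gamma+c},\qquad F(Y)^{\frac12}\le\varrho^{h\gamma-2\kappa},\qquad|\dot Y|\le\varrho^{1-2\eps}.
\end{equation}
We insert these bounds in \eqref{Gw}. Since $(2h+1)\gamma=3$,
\begin{equation}\label{close}
|w(A)-G(Y)|\le3\varrho^{2h\gamma+c-2\kappa}\varrho^{1-2\eps}\varrho^{\gamma-1-\kappa}\le\varrho^{3+c/2}.
\end{equation}
As $|w(A)|\le2\varrho^{3-2\eps}$, the lower bound in \eqref{F} gives $|Y|\le\varrho^{\gamma-O(\eps)}$. By the monotonicity of $\varrho$,
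\begin{equation}\label{Xi}
\Xi(t)\le\varrho(t)^{\gamma-O(\eps)} .
\end{equation}

\smallskip\noindent\textbf{Step 4: the bound on $t-t_0$.} Let $r$ be a power of two, and consider the part of $[t_0,t_1]$ where $r/2\le\varrho\le r$. There $A$ ranges over an interval of length at most $r^2$. We cut this range into $O(r^{-20\eps})$ pieces of length at most $r^{2+20\eps}$. On each piece, $b$ varies by at most $r^{1+7\eps}$ and $w$ by at most $r^{3+18\eps}$. By \eqref{K}, one of the following two cases holds throughout the piece.

\emph{First case: $|b|\ge r^{1+2\eps}$.} On the corresponding time interval, $Y$ is monotone with speed at least $r^{1+2\eps}$. By \eqref{Xi}, this interval has length at most $r^{\gamma-1-O(\eps)}$.

\emph{Second case: $|w|\ge r^{3+4\eps}$.} Then \eqref{close} and \eqref{F} give $|Y|\ge r^{\gamma+O(\eps)}$. By \eqref{F} and \eqref{three}, $R\ge r^{h\gamma+O(\eps)}$. Since $dA=R^2dt$, the corresponding time interval has length at most $r^{2-2h\gamma-O(\eps)}=r^{\gamma-1-O(\eps)}$.

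We sum over the pieces and over $r\le2\varrho(t)$. Here we use that $\gamma>1$, that is, $h<1$. The result is $t-t_0\le\varrho(t)^{\gamma-1-O(\eps)}$.

\smallskip\noindent\textbf{Step 5: conclusion.} Since $\eps\ll\kappa$, both inequalities in \eqref{boot} are strict at $t_1$. Moreover $t_1<2t_0$, by the choice of $\varrho_*$. Hence $\varrho(t_1)=\varrho_*$ and $A(2t_0)\ge\varrho_*^2/2$. By \eqref{QV},
\[
\sup_{t_0\le t\le2t_0}\|u(t)-u'(t,\cdot+y)\|_{L^2}\ge2c_0,
\]
with $c_0>0$ independent of $y$. The law of $u'$ does not depend on $y$, and its paths are continuous in $L^2$. For small $y$ we can therefore remove the translation, with an error at most $c_0$ outside an event of probability $\eta$. \qed

\section{Proof of Theorems \ref{main} and \ref{sob}}

In Theorem \ref{main}, we apply \eqref{H} with $\min(\beta,3/4)$ in place of $\beta$. Part (iv) is then Proposition \ref{uncond}, after decreasing $s$ if necessary.

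\subsection{Existence and uniqueness in law}\label{exist}
We start from a cylindrical Wiener process $\widetilde W$ and solve \eqref{ren} with $Z_k=\hat u_0(k)+\phi_k\widetilde B_k$. The solution satisfies $a_{-k}=\overline{a_k}$, by uniqueness. Let $\tau$ be the minimum of $1$ and of the first time at which the continuous function $\sup_k\jb k^\sigma|a_k(t)|$ exceeds its initial value by one. By Proposition \ref{lwp}, $\tau$ is a positive stopping time and $a\in\X^\sigma([0,\tau])$. We define
\[
X=3\mu\int_0^{t\wedge\tau}\sum_k|a_k|^2ds,\qquad\hat u(k)=e^{ik^3t-ikX}a_k,\qquad B_k=\int_0^te^{ik^3s-ikX}d\widetilde B_k .
\]
By L\'evy's theorem and Remark \ref{just}, $(u,\tau,W)$ is an admissible solution.

Conversely, the profile of any admissible solution solves \eqref{ren} with the Wiener process given by \eqref{Z}. By Proposition \ref{lwp}(b), it is a restriction of the maximal solution of \eqref{ren} in the union of the nested spaces $\X^\sigma$. The latter is a measurable function of $\widetilde W$, and $u$ is recovered from it by \eqref{profile}. This defines $\mathcal U$ and proves (i).

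\subsection{Pathwise uniqueness}
If the noise exponent is at least $3/4$, then \eqref{osgood} holds with $\beta=3/4$, and Proposition \ref{unique} gives pathwise uniqueness.

For the existence of a strong solution we use the Yamada-Watanabe construction (see \cite[Ch.~IV]{IW}). Take two copies of the solution of Section \ref{exist}, independent conditionally on $W$. They are solutions for the filtration that they generate together with $W$, so they agree up to $\tau\wedge\tau'$. Since $\tau$ is the hitting time of a continuous functional of $u$, we also have $\tau=\tau'$. The conditional law of the solution given $W$ is thus a Dirac mass, and the solution is strong. This proves (ii).

\subsection{Non-uniqueness}\label{nonuniq}
We prove the conclusion of (iii) under the assumption \eqref{rough}. Theorem \ref{main} corresponds to $E=\Z$ and $d=1$.

Let $(u,\tau,W)$ be an admissible solution and $\eta>0$, and take $t_0$ as in Proposition \ref{sep}. Put $U=(u(\cdot\wedge\tau),\tau)$, and let $U_0$ be $U$ stopped at time $t_0$. Let $\pi(W,U_0)$ be the conditional law of $U$ given $(W,U_0)$.

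The increments of $W$ after $t_0$ are independent of the past. So $(W^y,U_0)$ has the same law as $(W,U_0)$, for every $y\ge0$. We draw $U^y$ with law $\pi(W^y,U_0)$, independently of $U$ conditionally on $(W,U_0)$. Then $(U^y,W^y)$ has the law of $(U,W)$, and $U^y$ coincides with $U$ up to $t_0$. For $t\ge t_0$, the conditional laws of $U$ and $U^y$ stopped at $t$ depend only on $U_0$ and $W|_{[0,t]}$. As in the Yamada-Watanabe construction, $W$ is therefore a Wiener process for the filtration generated by $W$, $U$ and $U^y$. Hence Proposition \ref{sep} applies to this pair for small $y>0$.

As $y\to0$, $(W^y,U_0)$ converges a.s. to $(W,U_0)$, and its law does not change. By Lusin's theorem, $\pi(W^y,U_0)\to\pi(W,U_0)$ in probability. It follows that $(U,U^y)$ converges in law to $(U,U^0)$. The event in Proposition \ref{sep} is closed, so it has probability at least $1-7\eta$ for $y=0$ as well.

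Let $\pi_1$ and $\pi_2$ be the conditional laws of $u(\cdot\wedge\tau)|_{[0,2t_0]}$ given $W$ and given $(W,U_0)$, respectively. We have just shown that $\mathbb E\sum_f\pi_2(\{f\})^2\le7\eta$, the sum being over the atoms. Since $\pi_1=\mathbb E[\pi_2\,|\,W]$, Jensen's inequality gives
\[
\mathbb E\sum_f\pi_1(\{f\})^2\le7\eta .
\]
The left-hand side is the probability that two copies of $u(\cdot\wedge\tau)$, independent conditionally on $W$, agree on $[0,2t_0]$. Here $\eta$ is arbitrary, $t_0$ may be taken arbitrarily small, and $\PP(\tau<2t_0)\le\eta$. The two copies therefore differ a.s. on every interval $[0,t]$ with $0<t\le\tau\wedge\tau'$. In particular the conditional law of $u$ given $W$ has no atom, which gives the last two assertions of (iii).

\subsection{Back to Sobolev spaces}
For Theorem \ref{sob}(i), we take $\beta=\min(s,3/4)$. Then \eqref{H} holds, and so does \eqref{osgood}, since $2-2\beta\le2s$. The above proofs apply.

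For Theorem \ref{sob}(ii), we take
\[
d=\min(\tfrac14,1-2s),\qquad\beta=\tfrac12+\tfrac d8,\qquad E=\{\pm\lfloor j^{1/d}\rfloor:j\ge1\},\qquad\phi_k=\jb k^{-\beta}\mathbf 1_E(k).
\]
Then \eqref{rough} holds, $\beta-d>\frac14$ and $\beta-\frac d2>s$. Consequently $Z$ has a.s. a finite norm
\[
\|Z\|_{\mathcal Y}=\|Z\|_{\X^\sigma}+\sum_k\jb k^{\frac14}\|Z_k\|_V+\Big(\sum_k\jb k^{2s}\|Z_k\|_V^2\Big)^{\frac12}.
\]

We claim that $\|\I(a^1,a^2,a^3)\|_{\mathcal Y}\lesssim T^\theta\prod_i\|a^i\|_{\mathcal Y}$. Treating each triple as a block, the proof of Proposition \ref{tri} bounds its contribution to $\|\I_k\|_V$ by
\[
CT^\theta|k||\Omega|^{-\frac12}\prod_i\|a^i_{k_i}\|_V .
\]
If two of the numbers $|k-k_i|$ are at least $|k|/4$, then $|k||\Omega|^{-1/2}\lesssim1$. Otherwise all the $|k_i|$ are comparable to $|k|$, and $|\Omega|\gtrsim|k|$. In both cases $|k||\Omega|^{-1/2}\lesssim\min_i\jb{k_i}^{1/2}$. We place the weight in $k$ on the largest frequency and a weight of order $1/4$ on each of the two others, and apply Young's inequality. The term $ka^1_ka^2_ka^3_{-k}$ is controlled by taking two factors in $\X^\sigma$. This proves the claim.

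The construction of Section \ref{exist} can thus be carried out in $\mathcal Y$, with $\tau$ defined by the corresponding norm of $a(t)$. It gives an admissible solution in $C([0,\tau];H^s(\T))$, to which Section \ref{nonuniq} applies. This completes the proof of Theorem \ref{sob}. \qed

\end{document}
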